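\documentclass[a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\calQ}{\mathcal{Q}}
\newcommand{\calT}{\mathcal{T}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\Dual}{\mathbb{D}}
\newcommand{\bt}{\widetilde{b}}
\newcommand{\at}{\widetilde{\alpha}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Kos}{Kos}
\DeclareMathOperator{\pd}{pd}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\mult}{mult}

\newcounter{numero}[section]
\renewcommand{\thenumero}{(\thesection.\arabic{numero})}
\newenvironment{stat}[1]{\medskip\refstepcounter{numero}\noindent
{\scshape\thenumero\ #1.}\ \itshape}{\vspace{1ex}\par}
\newenvironment{note}[1]{\medskip\refstepcounter{numero}\noindent
{\scshape\thenumero\ #1.}\ }{\vspace{1ex}\par}
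\newenvironment{proof}{\noindent{\scshape Proof.}\ }{\hfill Q.E.D.\vspace{1ex}\par}

\title{A reflection inequality for the Bernstein-Sato polynomial of an arbitrary hypersurface}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that the symmetries known for Bernstein-Sato polynomials of free divisors of linear Jacobian type and of quasi-homogeneous isolated singularities are equality cases of an inequality valid for every hypersurface germ. The roots $-\alpha$ of the reduced Bernstein-Sato polynomial, counted with microlocal multiplicities, come in pairs such that $\alpha+\alpha^*$ is an integer $\leq\ell$. Here $\ell$ is read off from the Koszul cohomology of the Jacobian ideal. It is at most the number $d$ of variables, and it is $2$ for free divisors. This replaces $d$ by $\ell$ in M.~Saito's bound for the roots, and the proof uses no Hodge theory. We also show that, among all germs, Saito's original bound is attained exactly by the quasi-homogeneous isolated singularities.
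\end{abstract}

\section*{Introduction}

In \cite{NM} Narv\'aez Macarro proved that the Bernstein-Sato polynomial of a free divisor of linear Jacobian type is symmetric about $-1$. Granger and Schulze \cite{GS} had found the same symmetry for reductive linear free divisors. For a quasi-homogeneous isolated singularity in $d$ variables, the reduced polynomial $\bt(s)=b(s)/(s+1)$ is symmetric about $-d/2$. Narv\'aez Macarro asked for a common explanation of the two shifts $2$ and $d$. He also predicted that, for a general singularity, the failure of symmetry would be carried by some other $\DD[s]$-module (\cite{NM}, Introduction and Question (6.2)).

Here we treat an arbitrary singular germ $h:(\CC^d,0)\to(\CC,0)$. Call \emph{exponents} the opposites of the roots of $\bt(s)$. Along each component of the characteristic variety they form a finite multiset. We prove that this multiset has a canonical involution $\alpha\mapsto\alpha^*$ such that
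\begin{equation}\label{eq:main}
\alpha+\alpha^*\in\ZZ,\qquad \alpha+\alpha^*\leq \ell(h)
\end{equation}
(Theorem \ref{teo:main}). The integer $\ell(h)$ is the last degree $p$ in which the Koszul cohomology of the Jacobian ideal has projective dimension at least $p$ (see Definition \ref{def:ell}). It lies between the codimension $e$ of the singular locus and $d$. The gap in (\ref{eq:main}) is measured by an explicit holonomic $\DD[s]$-module, which gives a precise form to the prediction above.

The closest general result is the theorem of M.~Saito \cite[Theorem 0.4]{Sa94}, proved with mixed Hodge modules: all exponents lie in $[\at,d-\at]$, where $\at$ is the smallest one. From (\ref{eq:main}) we obtain the interval $[\at,\ell(h)-\at]$. For example, if $h$ is reduced and its modules of logarithmic forms have projective dimension at most $r$, then every exponent is at most $r+2-\at$, whatever the number of variables. We also decide when Saito's bound is sharp: $d-\at$ is an exponent if and only if $h$ is a quasi-homogeneous isolated singularity (Theorem \ref{teo:equality}). So the two extreme roots of $\bt(s)$ recognize these singularities among all germs in $d$ variables.
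\medskip

The idea of comparing a Bernstein module with its dual comes from \cite{NM}, where the dual is computed from a Spencer resolution. No such resolution is available in general. We use instead a self-dual Koszul complex which only maps to the microlocal Bernstein module, and we show that the dual map factors through a much smaller subcomplex. That subcomplex is built with Deligne's d\'ecalage, in the form used in \cite[\S 8]{BO}. Koszul cycles play a related role in \cite{BS} and \cite{Wa}.

For isolated singularities one has $\ell(h)=d$, and (\ref{eq:main}) then follows from the classical self-duality of the Brieskorn lattice. In that case Theorem \ref{teo:equality} is also close to known results; see \cite{Sa89,HS,Bar}. For locally quasi-homogeneous divisors in $\CC^3$, a partial symmetry of the roots was found by Bath \cite{Bath}.
\medskip

The paper is organized as follows. In \S 1 we introduce the exponents and the integer $\ell(h)$. In \S 2 we express the exponents by means of a lattice $G$ in the microlocal Bernstein module. In \S 3 we define the dual lattice and prove that a shift of it lies in $G$. In \S 4 we deduce (\ref{eq:main}) and its consequences. We add there the opposite inequality $\alpha+\alpha^*\geq e$ for Jacobian ideals with acyclic approximation complex. In \S 5 we study equality in Saito's bound, and in \S 6 we state what remains open. Appendix A contains the only argument that uses Hodge modules. It is needed in \S 5 alone.

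\section{Notations and depth conditions}

We write $\OO=\CC\{x_1,\dots,x_d\}$, $\mm$ for its maximal ideal, $\Omega^p$ for the germs of holomorphic $p$-forms and $\DD$ for the germs of differential operators. We fix a non-zero $h\in\mm^2$, not necessarily reduced, with partial derivatives $h_1,\dots,h_d$. The ideals
$$I=(h_1,\dots,h_d),\qquad J=(h,h_1,\dots,h_d)$$
have the same radical. We call $e$ their height.

The module
$$\calQ_h=\DD[s]h^s/\DD[s]Jh^s$$
is non-zero and holonomic over $\DD$. The minimal polynomial of $s$ on it is $\bt(s)$, and its roots are negative rational numbers \cite{Ma,Ka}. Let $\calQ_{h,\alpha}$ be the submodule on which $s+\alpha$ is nilpotent. The numbers $\alpha$ with $\calQ_{h,\alpha}\neq0$ are the \emph{exponents} of $h$, and $\at$ is the smallest of them.

\begin{stat}{Definition}
Let $\Lambda$ be an irreducible component of the characteristic variety of $\calQ_h$. The exponents of $h$ along $\Lambda$ are the elements of the multiset in which $\alpha$ occurs $\mult_\Lambda\calQ_{h,\alpha}$ times. We put $\beta_\Lambda(s)=\prod(s+\alpha)$, the product being taken over this multiset.
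\end{stat}

Every exponent occurs along some $\Lambda$. Recall that $\mult_\Lambda$ is additive on exact sequences of holonomic modules and is preserved by holonomic duality.
\medskip

For a sequence $a=(a_1,\dots,a_r)$ generating a non-zero proper ideal, let $\Kos(a)$ be its Koszul cochain complex, in degrees $0,\dots,r$. We denote its cycles, boundaries and cohomology by $Z^p$, $B^p$ and $H^p$.

\begin{stat}{Definition}\label{def:ell}
We put $\lambda(a)=\max\{p\ |\ H^p\neq0,\ \pd_\OO H^p\geq p\}$ and
$$\ell(h)=\min\{\lambda(h_1,\dots,h_d),\ \lambda(h,h_1,\dots,h_d)\}.$$
\end{stat}

One says that $J$ is \emph{strongly Cohen-Macaulay} if the non-zero cohomology modules of $\Kos(h,h_1,\dots,h_d)$ are Cohen-Macaulay of codimension $e$. Complete intersection ideals have this property.

\begin{stat}{Proposition}\label{prop:ell}
\begin{enumerate}
\item[(a)] $e\leq\ell(h)\leq d$. If $\OO/I$ has positive depth, then $\ell(h)\leq d-1$.
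\item[(b)] If $J$ is strongly Cohen-Macaulay, then $\ell(h)=\lambda(h,h_1,\dots,h_d)=e$.
\item[(c)] Let $h$ be reduced, $D=h^{-1}(0)$ and $k\geq2$. If $\pd\Omega^q(\log D)<q$ for all $q\geq k-1$, then $\ell(h)\leq k$.
\item[(d)] If $h$ is a reduced equation of a free divisor, then $J$ is strongly Cohen-Macaulay and $\ell(h)=e=2$.
\end{enumerate}
\end{stat}

\begin{proof}
For either sequence we have $H^p=0$ for $p<e$ and $H^e\neq0$. The support of $H^e$ has codimension $\geq e$, so $\pd H^e\geq e$. All projective dimensions are at most $d$, and $H^d=\OO/I$ for the first sequence. Now (a) and (b) follow from the Auslander-Buchsbaum formula.

For (c), view $\Kos(h,h_1,\dots,h_d)$ as exterior multiplication by $h\,dy+dh$, where $dy$ is an extra generator. An element $dy\wedge\eta+\omega$, with $\eta\in\Omega^q$ and $\omega\in\Omega^{q+1}$, is a cycle if and only if $h\omega=dh\wedge\eta$. Sending it to $\eta/h$ gives $Z^{q+1}\simeq\Omega^q(\log D)$. The exact sequence
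$$0\to Z^{p-1}\to\Kos^{p-1}\to Z^p\to H^p\to0$$
shows that $\pd H^p\leq\max\{\pd Z^p,\pd Z^{p-1}+2\}$. For $p>k$ this is at most $p-1$.

If $D$ is free, all the $\Omega^q(\log D)$ are free \cite{KS80}, so $\pd H^p\leq2$ for all $p$. Since $h$ is reduced, $e\geq2$. This gives (d).
\end{proof}

The next lemma turns the second sequence of Definition \ref{def:ell} into a sequence of partial derivatives.

\begin{stat}{Lemma}\label{lema:exp}
Let $f=\exp(y)h$, a germ in $d+1$ variables. Then $f$ and $h$ have the same reduced Bernstein-Sato polynomial, and the exponents of $f$ along $\Lambda\times T^*_\CC\CC$ are those of $h$ along $\Lambda$. The value of $\lambda$ on the partial derivatives of $f$ is $\lambda(h,h_1,\dots,h_d)$.
\end{stat}

\begin{proof}
The ring $\OO'=\CC\{x,y\}$ is faithfully flat over $\OO$. Up to a unit, the partial derivatives of $f$ are $h,h_1,\dots,h_d$, which gives the last assertion. Since $f^s=\exp(ys)h^s$, we have $\calQ_f=\OO'\otimes_\OO\calQ_h$, with $\partial_y$ acting as $\partial_y\otimes1+1\otimes s$. A good filtration of $\calQ_{h,\alpha}$ can be chosen stable under $s$. It induces a good filtration of $\calQ_{f,\alpha}$ with graded module $\OO'\otimes\gr\calQ_{h,\alpha}$, and the symbol of $\partial_y$ annihilates this module. The other assertions follow.
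\end{proof}

\section{Lattices in the microlocal Bernstein module}

In this section and the next one, $f\in\mm^2$ is a non-zero germ in $n$ variables with partial derivatives $f_1,\dots,f_n$, and $\OO$, $\DD$, $\Omega^p$ refer to these variables. Later $f$ will be $h$ or $\exp(y)h$.

Let $u$ be a central variable, $A=\DD[u]$ and $A_u=A[u^{-1}]$. Let $\theta$ be the derivation $u\partial_u$ of these rings. The \emph{microlocal Bernstein module} is $M=\OO[u,u^{-1}]\delta$, where $\delta$ behaves as $\exp(f/u)$:
$$\partial_i(g\delta)=(\partial_i(g)+u^{-1}f_ig)\delta,\qquad
\theta(g\delta)=(u\partial_u(g)-u^{-1}fg)\delta.$$
It is the module $\widetilde{\mathcal B}_f$ of \cite{Sa94}, with $\partial_t=-u^{-1}$ and $\partial_tt=\theta$. The Leibniz rule $\theta(Pm)=\theta(P)m+P\theta(m)$ holds for $P\in A_u$ and $m\in M$. In particular $\theta$ is $\DD$-linear and $\theta u=u(\theta+1)$. Moreover,
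$$M=A_u\Big/\sum_iA_u\nabla_i,\qquad \nabla_i=\partial_i-u^{-1}f_i.$$

\begin{stat}{Definition}
A lattice is a finitely generated $A$-submodule $L\subset M$ which is stable under $\theta$ and satisfies $L[u^{-1}]=M$. We denote by $G$ the smallest $\theta$-stable $A$-submodule containing $\delta$.
\end{stat}

The following statement is essentially in \cite{Ma} and \cite[Proposition 0.3]{Sa94}. We need the isomorphism itself, so we give the proof.

\begin{stat}{Proposition}\label{prop:G}
$G$ is a lattice. There is an isomorphism of $\DD$-modules $G/uG\simeq\calQ_f$ which takes $\theta$ to $-s$.
\end{stat}

\begin{proof}
Let $M^+=\bigoplus_{j\geq0}\OO u^{-j}\delta$ and $N=\DD[\theta]\delta\subset M^+$. The map
$$gu^{-j}\delta\longmapsto g\,s(s-1)\cdots(s-j+1)f^{s-j}$$
is injective and $\DD$-linear on $M^+$, and it takes $\theta$ to $-s$. It identifies $N$ with $\DD[s]f^s$, which is finitely generated over $\DD$ by \cite{Ka}. Hence $G=\sum_{k\geq0}u^kN$ is a lattice.

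Let $N'\subset N$ be the $\DD[\theta]$-submodule generated by $f\delta=-u\theta\delta$ and the $f_i\delta=u\partial_i\delta$. Then $N/N'\simeq\calQ_f$ and $N'\subset N\cap uG$. Since $G=N+uG$, it remains to prove the opposite inclusion.

The coefficient of $u^0\delta$ is a $\DD$-linear map $\varepsilon:M^+\to\OO$ with $\varepsilon\circ\theta=0$. Any $v\in N$ can be written as
$$v=g\delta+P_0(\theta)\theta\delta+\sum_iP_i(\theta)\partial_i\delta,\qquad g\in\OO,\quad P_i\in\DD[\theta],$$
and then $\varepsilon(v)=g$. So $\varepsilon(v)=0$ implies $uv\in N'$. Now let $m=\sum_{k=1}^ru^kv_k$ belong to $N$, with $v_k\in N$. The coefficient of $u^r\delta$ in $m$ is $\varepsilon(v_r)$, and it vanishes. Thus $uv_r\in N'$. If $r>1$ this allows us to lower $r$, and if $r=1$ it says that $m\in N'$.
\end{proof}

Any lattice $L$ satisfies $u^kG\subset L\subset u^{-k}G$ for large $k$. Therefore the quotient of two nested lattices is holonomic over $\DD$, and it is the finite direct sum of its generalized $\theta$-eigenspaces. By its \emph{exponents along $\Lambda$} we mean the eigenvalues of $\theta$, each one counted with the multiplicity along $\Lambda$ of its generalized eigenspace. The exponents of a lattice $L$ are those of $L/uL$, and we write $\beta_{L,\Lambda}(s)=\prod(s+\alpha)$ for their polynomial. So the exponents of $G$ are those of $f$, and passing from $L$ to $u^kL$ adds $k$ to every exponent.

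\begin{stat}{Lemma}\label{lema:nested}
Let $L'\subset L$ be lattices. The exponents of $L'$ along $\Lambda$ are obtained by adding a non-negative integer to each exponent of $L$ along $\Lambda$. If $\tau(s)=\prod(s+\alpha)$ is the product over the exponents of $L/L'$ along $\Lambda$, then
$$\beta_{L',\Lambda}(s)\,\tau(s)=\beta_{L,\Lambda}(s)\,\tau(s+1).$$
\end{stat}

\begin{proof}
Using the finite chain of lattices $L'+u^kL$, $k\geq0$, we may assume $uL\subset L'$. We then have exact sequences
$$0\to L'/uL\to L/uL\to L/L'\to0,$$
$$0\to uL/uL'\to L'/uL'\to L'/uL\to0.$$
Multiplication by $u$ is a $\DD$-linear isomorphism $L/L'\to uL/uL'$ which raises the eigenvalues by $1$. Both assertions follow.
\end{proof}

\section{Duality}

Let $*$ be the anti-automorphism of $A_u$ which fixes $\OO$ and changes the sign of $u$ and of each $\partial_i$. It preserves $A$, commutes with $\theta$ and satisfies $\nabla_i^*=-\nabla_i$. We use it to turn right modules into left modules, and we put
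$$\Dual(-)=R\Hom_A(-,A)[n].$$
The same notation is used over $A_u$. On bounded complexes of finitely generated modules, $\Dual$ commutes with inverting $u$.
\medskip

Let $C$ be the complex whose term in cohomological degree $p-n$ is $C^{(p)}=A_u\otimes_\OO\Omega^p$. Its differential is $\nabla=\nabla^0-u^{-1}df\wedge$, where
$$\nabla^0(P\otimes\omega)=\sum_iP\partial_i\otimes(dx_i\wedge\omega)-P\otimes d\omega.$$
In the basis given by the products of the $dx_i$, this is the Koszul complex of the right multiplications by $\nabla_1,\dots,\nabla_n$. The substitution $\partial_i\mapsto\nabla_i$ is an automorphism of $A_u$. Hence $C$ is a free resolution of $M$, with augmentation $P\otimes dx_1\wedge\dots\wedge dx_n\mapsto P\delta$.

The terms
$$K^{(p)}=u^{-p}A\otimes_\OO\Omega^p$$
form a subcomplex $K\subset C$ of free $A$-modules. Since $\nabla_i^*=-\nabla_i$, the exterior product gives, with suitable signs, an isomorphism $\Dual C\simeq C$. We fix it. It identifies $\Dual M$ with $M$, and inspection of the powers of $u$ shows that it induces
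\begin{equation}\label{eq:K-dual}
\Dual K=u^nK,\qquad\Dual(u^nK)=K.
\end{equation}

\begin{stat}{Proposition}\label{prop:dual}
For a lattice $L$, the complex $\Dual L$ is concentrated in degree $0$ and is identified with a lattice $L^\vee\subset M$. The module $L^\vee/uL^\vee$ is the holonomic dual of $L/uL$, and $\theta$ acts on it as the opposite of the transpose of $\theta$. In particular, the exponents of $L^\vee$ along $\Lambda$ are the opposites of those of $L$.
\end{stat}

\begin{proof}
Put $X^j=\Ext^j_A(L,A)$. Since $L$ has no $u$-torsion,
$$\Ext^j_A(L,A/uA)=\Ext^j_\DD(L/uL,\DD),$$
and this vanishes for $j\neq n$ by holonomicity. So $u$ is injective on $X^n$ and surjective on $X^j$ for $j\neq n$. For $j\neq n$ the finitely generated module $X^j$ is also killed by a power of $u$, because $X^j[u^{-1}]=\Ext^j_{A_u}(M,A_u)=0$. It is therefore zero. It follows that $L^\vee=X^n$ embeds in $\Dual M=M$, that it spans $M$ after inverting $u$, and that $L^\vee/uL^\vee=\Ext^n_\DD(L/uL,\DD)$.

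To define $\theta$ on $X^n$, lift $\theta$ to an endomorphism $\widetilde\theta$ of a free resolution of $L$ satisfying the Leibniz rule, and let $\theta$ act on cochains by $\varphi\mapsto\theta\circ\varphi-\varphi\circ\widetilde\theta$. Two lifts differ by an $A$-linear null-homotopic map, so the action on $X^n$ is well defined. It is compatible with inverting $u$. Since $\theta$ is zero on $A/uA$, its reduction modulo $u$ is the one stated.

We still have to check that, on $\Dual M=M$, this action is the given one. The operator $\widetilde\theta(P)=\theta(P)-Pu^{-1}f$ on $A_u$ lifts $\theta$. It commutes with right multiplication by $\nabla_i$, because $\theta(\nabla_i)=u^{-1}f_i=[\nabla_i,u^{-1}f]$. Applied to each coefficient, it gives a lift of $\theta$ to $C$. Let $\varphi$ be the cochain dual to $dx_1\wedge\dots\wedge dx_n$, whose class is $\pm\delta$. Then $\theta\varphi=\varphi\cdot u^{-1}f$. As $(u^{-1}f)^*=-u^{-1}f$, this is the relation $\theta\delta=-u^{-1}f\delta$.
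\end{proof}

Projective dimensions enter through the next lemma. We regard $\DD$-modules as $A$-modules killed by $u$.

\begin{stat}{Lemma}\label{lema:vanishing}
Let $L$ be a lattice and $H$ a finitely generated $\OO$-module. Then $\Ext^j_A(L,\DD\otimes_\OO H)=0$ for $j<n-\pd H$.
\end{stat}

\begin{proof}
We have just seen that $\Ext^j_A(L,\DD)=0$ for $j<n$. Since $\DD$ is flat over $\OO$, the module $\DD\otimes_\OO H$ has a finite free resolution over $\DD$ of length $\pd H$. We conclude by dimension shifting.
\end{proof}

From now on $\Kos=(\Omega^\bullet,df\wedge)$ is the Koszul complex of $f_1,\dots,f_n$, with cycles $Z^p$, boundaries $B^p$ and cohomology $H^p$. Its truncation $\tau_{\leq k}\Kos$ has terms $\Omega^p$ for $p<k$, $Z^k$ for $p=k$, and $0$ for $p>k$.

The elements $c\in A\otimes\Omega^\bullet$ such that $\nabla c\in A\otimes\Omega^\bullet$ form a subcomplex $E\subset C$ of finitely generated $A$-modules. Explicitly,
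$$E^{(p)}=(\DD\otimes Z^p)\oplus(uA\otimes\Omega^p).$$
For $0\leq k\leq n$ we put
$$K_k=K\cap u^{-k}E.$$
Its last term is $K_k^{(n)}=u^{-k}A\otimes\Omega^n$.

\begin{stat}{Lemma}\label{lema:filtration}
\begin{enumerate}
\item[(a)] The complex $K/K_k$ has a finite filtration with graded pieces $\DD\otimes(\Kos/\tau_{\leq i}\Kos)[n]$, $i\geq k$.
\item[(b)] The complex $u^{-k}E/K_k$ has a finite filtration with graded pieces $\DD\otimes(\tau_{\leq i}\Kos)[n]$, $i<k$.
\end{enumerate}
\end{stat}

\begin{proof}
Filter $C$ by the subcomplexes $u^jK$, $j\in\ZZ$. The $j$-th graded piece has terms $u^{j-p}\DD\otimes\Omega^p$ and differential $-u^{-1}df\wedge$, so it is isomorphic to $\DD\otimes\Kos[n]$. In an element of $u^{-k}E^{(p)}$, the coefficient of $u^{j-p}$ is arbitrary if $p<j+k$, belongs to $\DD\otimes Z^p$ if $p=j+k$, and is zero if $p>j+k$. So the $j$-th graded piece of $u^{-k}E$ is $\DD\otimes(\tau_{\leq j+k}\Kos)[n]$. We get (a) from the indices $j\geq0$ and (b) from the indices $j<0$. The filtrations are finite because $u^{n-k}K\subset u^{-k}E\subset u^{-k}K$.
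\end{proof}

\begin{stat}{Theorem}\label{teo:inclusion}
Let $\lambda=\lambda(f_1,\dots,f_n)$. Then $u^\lambda G^\vee\subset A\delta\subset G$.
\end{stat}

\begin{proof}
The augmentation restricts to a morphism $u^nK\to G$. By (\ref{eq:K-dual}) and Proposition \ref{prop:dual}, its dual is a morphism
\begin{equation}\label{eq:rho}
\rho:G^\vee\longrightarrow K
\end{equation}
in the derived category of $A$-modules. After inverting $u$, it becomes the isomorphism $\Dual M\simeq C$ which we used to identify $\Dual M$ with $M$. So the composition of $\rho$ with the augmentation $K\to M$ is the inclusion $G^\vee\subset M$.

Let $p>\lambda$. Then $H^p=0$ or $\pd H^p<p$, and Lemma \ref{lema:vanishing} gives
$$\Hom\big(G^\vee,(\DD\otimes H^p)[n-p]\big)=\Ext_A^{n-p}(G^\vee,\DD\otimes H^p)=0.$$
By Lemma \ref{lema:filtration}(a), $K/K_\lambda$ is a finite iterated extension, in the derived category, of objects $(\DD\otimes H^p)[n-p]$ with $p>\lambda$. Hence $\Hom(G^\vee,K/K_\lambda)=0$, and $\rho$ factors through $K_\lambda$.

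Taking cohomology in degree $0$, we see that the inclusion $G^\vee\subset M$ factors through $H^0(K_\lambda)\to M$. The image of this last map is $u^{-\lambda}A\delta$.
\end{proof}

An inclusion in the other direction needs a hypothesis. The \emph{approximation complex} of $f_1,\dots,f_n$ is $\OO[\xi_1,\dots,\xi_n]\otimes H^\bullet$, with differential $\sum_i\xi_i\,dx_i\wedge$. It is called \emph{acyclic} if it is exact except at its last term. The same definition applies to any finite sequence, and acyclicity depends only on the ideal which the sequence generates \cite{HSV82,HSV83}.

\begin{stat}{Theorem}\label{teo:reverse}
Assume that $f\in(f_1,\dots,f_n)$ and that this ideal has height $e$ and an acyclic approximation complex. Then $G\subset u^eG^\vee$.
\end{stat}

\begin{proof}
If $f=\sum a_if_i$, then $\theta\delta=-\sum a_i\partial_i\delta$. So $G=A\delta$.

We first show that the augmentation $E\to G$ is a quasi-isomorphism. Sending $z+u\eta\in E^{(p)}$ to the class of $z$ defines a surjective morphism of complexes
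$$E/uE\longrightarrow(\DD\otimes H^\bullet,\nabla^0)[n].$$
Its kernel has terms $(\DD\otimes B^p)\oplus(u\DD\otimes\Omega^p/Z^p)$. This kernel is exact: its graded pieces for the filtration by the $u^jK$ are given by the isomorphisms $df\wedge:\Omega^p/Z^p\to B^{p+1}$. Now filter $\DD\otimes H^p$ by the order of operators, shifted by $p$. The associated graded complex is the approximation complex. Hence $H^i(E/uE)=0$ for $i<0$.

So $u$ is injective on $H^0(E)$ and surjective on $H^i(E)$ for $i<0$. These modules are finitely generated and $E[u^{-1}]=C$. It follows that $H^i(E)=0$ for $i<0$ and that $H^0(E)$ embeds in $M$, with image $A\delta=G$.

Since $H^p=0$ for $p<e$, Lemma \ref{lema:filtration}(b) shows that $K_e\to u^{-e}E$ is a quasi-isomorphism. We obtain a morphism
$$u^{-e}G\simeq u^{-e}E\simeq K_e\longrightarrow K,$$
which becomes the identity of $M$ after inverting $u$. Its dual $u^nK\to u^eG^\vee$ has the same property. On cohomology in degree $0$ it gives $A\delta\subset u^eG^\vee$.
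\end{proof}

\section{The reflection inequality for Bernstein-Sato polynomials}

We return to the germ $h$ of \S 1 and write $\ell=\ell(h)$. We take $f=h$ if $\ell=\lambda(h_1,\dots,h_d)$, and $f=\exp(y)h$ otherwise. In the second case we identify $\Lambda$ with $\Lambda\times T^*_\CC\CC$, as in Lemma \ref{lema:exp}. By Theorem \ref{teo:inclusion} we can form the \emph{defect module}
$$\calT=G/u^\ell G^\vee.$$
It is a holonomic $\DD$-module with an action of $s=-\theta$. Let $\tau_\Lambda(s)=\prod(s+\alpha)$ be the product over its exponents along $\Lambda$.

\begin{stat}{Theorem}\label{teo:main}
Let $h\in\mm^2$ be any non-zero germ, $\Lambda$ a component of the characteristic variety of $\calQ_h$, and $c\in\QQ/\ZZ$. Let $\alpha_1\leq\dots\leq\alpha_m$ be the exponents of $h$ along $\Lambda$ in the class $c$, and let $\alpha_1^*\geq\dots\geq\alpha^*_{m'}$ be those in the class $-c$. Then $m=m'$ and
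$$\alpha_i+\alpha_i^*\leq\ell(h),\qquad i=1,\dots,m.$$
Moreover,
\begin{equation}\label{eq:functional}
\beta_\Lambda(-s-\ell)\,\tau_\Lambda(s)=\pm\,\beta_\Lambda(s)\,\tau_\Lambda(s+1).
\end{equation}
Equality holds for all $\Lambda$, $c$ and $i$ if and only if $\calT=0$. In that case $\bt(s)=\pm\bt(-s-\ell)$.
\end{stat}

\begin{proof}
By Lemma \ref{lema:exp} and Proposition \ref{prop:G}, the exponents of $G$ along $\Lambda$ in the class $c$ are $\alpha_1\leq\dots\leq\alpha_m$. By Proposition \ref{prop:dual}, those of $u^\ell G^\vee$ are $\ell-\alpha_1^*\leq\dots\leq\ell-\alpha^*_{m'}$.

Apply Lemma \ref{lema:nested} to $u^\ell G^\vee\subset G$. It gives a bijection from the first list to the second which decreases no element. So $m=m'$, and since both lists are sorted, $\alpha_i\leq\ell-\alpha_i^*$. The formula of the same lemma is (\ref{eq:functional}).

All the inequalities along $\Lambda$ are equalities exactly when $\tau_\Lambda(s)=\tau_\Lambda(s+1)$, that is, when $\tau_\Lambda=1$. The module $\calT$ is a quotient of some $G/u^kG$, so the components of its characteristic variety are among the $\Lambda$. Hence all the $\tau_\Lambda$ are $1$ if and only if $\calT=0$. In that case Proposition \ref{prop:dual} identifies $G/uG$ with its holonomic dual, and $\theta$ with the transpose of $\ell-\theta$. So $\theta$ and $\ell-\theta$ have the same minimal polynomial.
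\end{proof}

\begin{stat}{Corollary}\label{cor:bound}
All the exponents of $h$ lie in $[\at,\ell(h)-\at]$. The $\DD$-module $\OO[h^{-1}]$ is generated by $h^{-k}$ for $k=\max\{1,\ell(h)-1\}$.
\end{stat}

\begin{proof}
Every exponent $\alpha$ occurs along some $\Lambda$, and $\alpha^*\geq\at$. If $\alpha$ is an integer, then $\alpha^*$ is a positive integer, so $\alpha\leq\ell-1$. Thus $b(s)$ has no integer root smaller than $-k$, and Bernstein's functional equation gives the second assertion.
\end{proof}

\begin{stat}{Corollary}\label{cor:forms}
Let $h$ be reduced, and assume that $\pd\Omega^q(\log D)\leq r$ for all $q$. Then $\alpha+\alpha^*\leq r+2$ for all exponents, and these lie in $[\at,r+2-\at]$. In particular, for any singular free divisor the roots of $b(s)$ lie in $[-2+\at,-\at]$.
\end{stat}

\begin{proof}
Apply Proposition \ref{prop:ell}(c) with $k=r+2$. For $r=0$ we get $\at\leq1$, so the last interval also contains the root $-1$.
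\end{proof}

For free divisors of linear Jacobian type, the last assertion follows from \cite[Corollary (4.2)]{NM}. See \cite[Remark (4.4)]{NM} for its relation to a question of Torrelli.

\begin{stat}{Corollary}\label{cor:two-sided}
If the approximation complex of $J$ is acyclic, then
$$e\leq\alpha_i+\alpha_i^*\leq\ell(h)$$
in Theorem \ref{teo:main}. If $J$ is of linear type and strongly Cohen-Macaulay, both bounds are equal to $e$ and $\bt(s)=\pm\bt(-s-e)$.
\end{stat}

\begin{proof}
Theorem \ref{teo:reverse} applies to $f=\exp(y)h$. The lower bound follows from Lemma \ref{lema:nested} applied to $G\subset u^eG^\vee$, by the argument of Theorem \ref{teo:main}.

Suppose that $J$ is of linear type. For each prime $\mathfrak p\supset J$, the minimal number of generators of $J_{\mathfrak p}$ is then its analytic spread, which is at most the height of $\mathfrak p$. A strongly Cohen-Macaulay ideal with this property has an acyclic approximation complex \cite[Theorem 2.6]{HSV82}. By Proposition \ref{prop:ell}(b) and Theorems \ref{teo:inclusion} and \ref{teo:reverse}, we get $G=u^eG^\vee$. The symmetry follows as in Theorem \ref{teo:main}.
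\end{proof}

This contains the symmetry for free divisors of linear Jacobian type ($e=2$) and for quasi-homogeneous isolated singularities ($e=d$). Taking a quasi-homogeneous isolated singularity in $e$ of the $d$ variables, we see that Theorem \ref{teo:main} is sharp for every value of $\ell$ between $1$ and $d$.

\begin{note}{Example}
Two non-symmetric polynomials are recorded in \cite[\S 6]{NM}. For $h=x_1x_2x_3(x_1+x_2+x_3)$ the exponents are $3/4$, $1$, $5/4$ and $3/2$. The pairs have sums $3/4+5/4=2$, $1+1=2$ and $3/2+3/2=3$. So $\ell(h)=3$, and the bound is attained although there is no symmetry. For the generic $N\times N$ determinant the exponents are $2,\dots,N$ and $e=4$. Corollary \ref{cor:bound} gives $\ell(h)\geq N+2$. Thus, for $N\geq3$, the Jacobian ideal is not strongly Cohen-Macaulay, although it is Cohen-Macaulay and of linear type.
\end{note}

\section{The case of equality in Saito's bound}

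In this section we take $f=h$ and $n=d$. Let $\pi$ be the $\DD$-linear projection of $G$ onto the generalized eigenspace of $G/uG$ for the eigenvalue $\at$. The following lemma is proved in Appendix A.

\begin{stat}{Lemma}\label{lema:unit}
Let $g\in\OO$ satisfy $\mm^kg\subset I$ for some $k$. If $\pi(g\delta)\neq0$, then $g$ is a unit.
\end{stat}

\begin{stat}{Theorem}\label{teo:equality}
For any non-zero germ $h\in\mm^2$, these conditions are equivalent:
\begin{enumerate}
\item[(a)] $h$ has an isolated singularity and is quasi-homogeneous in suitable coordinates.
\item[(b)] $\bt(s)=\pm\bt(-s-d)$.
\item[(c)] $d-\at$ is an exponent of $h$.
\end{enumerate}
\end{stat}

\begin{proof}
The implication (a) $\Rightarrow$ (b) is classical, and it is a case of Corollary \ref{cor:two-sided}. The implication (b) $\Rightarrow$ (c) is immediate. Assume (c), and put $G'=u^dG^\vee$. By Theorem \ref{teo:inclusion} we have $G'\subset A\delta\subset G$. By Proposition \ref{prop:dual}, $\at$ is an eigenvalue of $\theta$ on $G'/uG'$.
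\medskip

\noindent\emph{Step 1: $\pi(G')\neq0$.} Choose $k\geq1$ with $u^kG\subset uG'$. The eigenvalues of $\theta$ on $uG/u^kG$ are at least $\at+1$. So the generalized $\at$-eigenspace of $G/u^kG$ maps injectively to $G/uG$. It contains the generalized $\at$-eigenspace of $G'/u^kG$, which is non-zero because it maps onto that of $G'/uG'$.
\medskip

\noindent\emph{Step 2: the singularity is isolated.} Let
$$P=H^0(u^dK)=A\Big/\sum_iA(u\partial_i-h_i),\qquad\text{so that}\quad P/uP=\DD\otimes_\OO(\OO/I).$$
By (\ref{eq:rho}), the inclusion $G'\subset M$ factors through an $A$-linear map $G'\to P$. Let $I'=\bigcup_k(I:\mm^k)$. The module $\OO/I'$ is zero or has projective dimension less than $d$. By Lemma \ref{lema:vanishing} with $j=0$, the composition $G'\to P\to\DD\otimes(\OO/I')$ is zero. Therefore
$$G'\subset\DD I'\delta+uG.$$
By Step 1, some $g\in I'$ satisfies $\pi(g\delta)\neq0$. It is a unit by Lemma \ref{lema:unit}. So $I$ contains a power of $\mm$.
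\medskip

\noindent\emph{Step 3: $h\in I$.} Now $h_1,\dots,h_d$ is a regular sequence, so $u^dK/u^{d+1}K$ has cohomology only in degree $0$. Hence $P$ has no $u$-torsion, and $P\to A\delta$ is an isomorphism. Let $Q\delta\in G'$, with $Q\in A$. As $G'$ is stable under $\theta$,
$$Qh\delta=u\,\theta(Q)\delta-u\,\theta(Q\delta)\in uA\delta.$$
This says that the class of $Q$ in $\DD\otimes(\OO/I)$ lies in the kernel of $1\otimes h$. By flatness, that kernel is $\DD\otimes((I:h)/I)$. Thus
$$G'\subset\DD\,(I:h)\,\delta+uG.$$
By Step 1, some $g\in(I:h)$ satisfies $\pi(g\delta)\neq0$. Lemma \ref{lema:unit} applies to $g$ by Step 2, so $g$ is a unit and $h\in I$.
\medskip

Finally, by K.~Saito's theorem \cite{KS71}, an isolated singularity with $h\in I$ is quasi-homogeneous in suitable coordinates.
\end{proof}

\section{Open questions}

Theorem \ref{teo:equality} determines the germs whose reduced polynomial is symmetric about $-d/2$. We have not obtained such a classification for the other centres. Corollary \ref{cor:bound} only shows that a symmetry about $-k/2$ requires $k\leq\ell(h)$.

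\begin{note}{Question}
Can the vanishing of $\calT$ be characterized, for an arbitrary germ, in terms of the Rees algebra of $J$?
\end{note}

\begin{note}{Question}
We do not claim that $\ell(h)$ is optimal for each individual germ. Is there a description by commutative algebra of the smallest $k$ such that $u^kG^\vee\subset G$?
\end{note}

\begin{note}{Question}
Can Lemma \ref{lema:unit} be proved without Hodge modules? This would make the whole paper independent of them.
\end{note}

\section*{Appendix A}
\setcounter{numero}{0}
\renewcommand{\thenumero}{(A.\arabic{numero})}

We prove Lemma \ref{lema:unit}. For isolated singularities it is a known property of the $V$-filtration on the Jacobian algebra. The point here is to allow an arbitrary singular locus. We keep the notations of \S 5, and we use the following results of M.~Saito.

\begin{note}{The microlocal $V$-filtration}\label{fact:V}
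(\cite[\S\S 1--2]{Sa94}.) The module $M$ has an exhaustive decreasing filtration by lattices $V^\alpha$, discretely indexed by $\QQ$, such that $uV^\alpha=V^{\alpha+1}$ and $\theta-\alpha$ is nilpotent on $\gr_V^\alpha M$. Put $F_pM=\bigoplus_{j\leq p}\OO u^{-j}\delta$. Up to a shift of $F$, the filtered $\DD$-module $(\gr_V^\alpha M,F)$ is a direct summand of the one underlying the mixed Hodge module of vanishing cycles of $h$.
\end{note}

\begin{note}{Hodge modules along a hyperplane}\label{fact:H}
(\cite[\S\S 3.1--3.2]{Sa88}, \cite[\S 2]{Sa90}.) Let $(W,F)$ underlie a mixed Hodge module, and let $x$ be a coordinate. Let $W''$ be the largest quotient of $W$ supported on $x=0$, and let $W'$ be the kernel of $W\to W''$.
\begin{enumerate}
\item[(1)] With the induced filtrations, $W'$ and $W''$ underlie mixed Hodge modules.
\item[(2)] If $V_x$ is the Kashiwara-Malgrange filtration along $x=0$, then $x$ is injective on $V_x^{>0}W'$, and $F_pW'=\sum_{j\geq0}\partial_x^j(F_{p-j}W'\cap V_x^{>0}W')$.
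\item[(3)] If $W$ is supported on $x=0$, then $xF_pW\subset F_{p-1}W$.
\end{enumerate}
These constructions commute with direct sums of filtered $\DD$-modules. So they can be applied, with the same properties, to direct summands.
\end{note}

\noindent{\scshape Proof of Lemma \ref{lema:unit}.}
Since the $V^\alpha$ are lattices, $V^N\subset uG$ for large $N$. As $\calQ_h\neq0$, we have $\delta\notin uG$. So there is a largest $\gamma$ with $\delta\in V^\gamma$. Then $G\subset V^\gamma$ and $uG\subset V^{>\gamma}$. The map $G/uG\to\gr_V^\gamma M$ is non-zero, so $\gamma$ is an exponent. All exponents are at least $\gamma$, because $G/uG$ is a subquotient of $V^\gamma/V^N$. Hence $\gamma=\at$. In the same way, the image of $G\cap V^{>\at}$ in $G/uG$ has only eigenvalues greater than $\at$, so $\pi$ vanishes on $G\cap V^{>\at}$.

Let $W_0=\gr_V^{\at}M$. We have $F_{-1}W_0=0$, because $F_{-1}M\subset uG$. Suppose that $g\in\mm$ and $\mm^kg\subset I$, and let $w\in F_0W_0$ be the class of $g\delta$. It is enough to show that $w=0$. Since $I\delta\subset uG$, we know that $\mm^kw=0$.

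For $i=1,\dots,d$, let $W_i$ be the largest quotient of $W_{i-1}$ supported on $x_i=0$, and let $W'_{i-1}$ be the kernel of $W_{i-1}\to W_i$. All these modules have $F_{-1}=0$. By \ref{fact:H}(2), $F_0W'_{i-1}$ is contained in $V_{x_i}^{>0}W'_{i-1}$, so it has no $x_i$-torsion. Consequently, if the image of $w$ in $W_i$ is zero, so is its image in $W_{i-1}$.

The module $W_d$ is supported at the origin. By \ref{fact:H}(3), $\mm F_0W_d\subset F_{-1}W_d=0$. The image of $w$ in $W_d$ is $g$ times an element of $F_0W_d$, so it is zero. Descending from $i=d$ to $i=1$, we get $w=0$.\hfill Q.E.D.

\end{document}
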